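\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem*{problem}{Problem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{Definition}{Definition}
\newtheorem{Remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\gl}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dist}{dist}
\newcommand{\mA}{\mathbb A}
\newcommand{\mR}{\mathbb R}
\newcommand{\mK}{\mathbb K}
\newcommand{\fX}{\mathfrak X}

\title[Scars on closed geodesics]{Scars of Laplace eigenfunctions on closed geodesics of real, complex and quaternionic hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that exact Laplace eigenfunctions of a closed negatively curved manifold can be scarred along a closed geodesic, in the sense of Heller, by a power of the frequency $\lambda$. This happens on every closed real, complex or quaternionic hyperbolic manifold which is arithmetic of simplest type and has real dimension $m\ge4$, along a dense family of closed geodesics. In particular it happens on every closed quaternionic hyperbolic manifold. The average intensity of an eigenfunction in a beam around a geodesic is $O(\lambda^{1-m})$. We find eigenfunctions of intensity $\gg\lambda^{-3}$, $\lambda^{-5}$ and $\lambda^{-9}$ in the three geometries, whatever the dimension, and we show that the enhancement is present at every point of the periodic orbit. The proof places the beam in a space of theta lifts and bounds the dimension of that space in unit spectral windows.
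\end{abstract}
\maketitle

\section{Introduction}
How far the eigenfunctions of a chaotic system remember its unstable periodic orbits is one of the basic questions of quantum chaos. Closed manifolds of negative curvature are the standard setting in which to ask it.

In 1984 Heller~\cite{He} observed numerically that some eigenfunctions of the stadium are enhanced along unstable periodic orbits, and he called these enhancements \emph{scars}. Rudnick and Sarnak~\cite{RS} conjectured that in negative curvature eigenfunctions equidistribute, so that no closed geodesic retains a positive proportion of the mass. Lindenstrauss~\cite{Li} proved this for Hecke eigenfunctions on compact congruence surfaces, and Anantharaman~\cite{An} excluded complete concentration on a closed geodesic in general. Neither the conjecture nor these theorems decide whether scars in Heller's weaker sense exist. Known constructions concern quantum cat maps~\cite{FND}, the neutrally stable orbits of the stadium~\cite{Ha}, and quasimodes~\cite{Br,EN,ES}.

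On the other hand, Rudnick and Sarnak~\cite{RS} used theta lifts to produce eigenfunctions which are large at certain \emph{points} of arithmetic hyperbolic $3$-manifolds. Donnelly~\cite{Do} and Brumley and Marshall~\cite{BM} extended their argument to higher dimension and higher rank. In this paper we carry the argument over from points to periodic orbits, in all three classical geometries of rank one, and obtain exact eigenfunctions with scars of polynomial strength. Remark~\ref{r:earlier} describes the relation with \cite{BM} more closely.

\subsection{Notation}
Let $F$ be a totally real number field and $\mA$ its ring of adeles. Let $D$ be either $F$, a totally imaginary quadratic extension of $F$, or a totally definite quaternion algebra over $F$, with its standard involution. Put $\kappa=\dim_FD$. At a real place, $D$ becomes $\mK=\mR$, $\mathbb C$ or $\mathbb H$.

Let $V$ be an anisotropic Hermitian right $D$-space of dimension $n+1\ge3$. We assume that $V$ has signature $(n,1)$ at one real place $v_0$ and is positive definite at the others. We write $G$ for its isometry group and $V_\mR$ for its completion at $v_0$. The negative lines of $V_\mR$ form the hyperbolic space $\fX$ over $\mK$, of real dimension
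\[
m=\kappa n .
\]
We normalize its largest sectional curvature to be $-1$. Fix an $\mathcal O_F$-lattice $L\subset V$ and let $\Gamma_L$ be its stabilizer in $G(F)$. A closed manifold $M=\Gamma\backslash\fX$ is \emph{of simplest type} if $\Gamma$ is commensurable with the image of some such $\Gamma_L$. We impose no congruence condition on $\Gamma$.

The Laplacian $\Delta$ is non-negative. An \emph{eigenfunction of frequency} $\lambda\ge0$ is a function $\phi$ with $\Delta\phi=\lambda^2\phi$ and $\|\phi\|_2=1$. For $r\ge1$ we put
\[
d_r=2\kappa(r-1)+1 .
\]
Implied constants may depend on all fixed data, but never on a frequency.

\subsection{Rational geodesics and beams}
For a $D$-subspace $W\subset V$, let $\fX_W\subset\fX$ be the set of negative lines in $W_\mR$. We use the same letter for a closed geodesic of $M$ and for a fixed lift of it to $\fX$.

\begin{Definition}
The \emph{rank} of a geodesic $\gamma$ is the least dimension of a subspace $W$ with $\gamma\subset\fX_W$. We call $\gamma$ \emph{rational} if it consists of the negative lines spanned by vectors of $v\mR+w\mR$, where $v,w\in V$ are non-zero and orthogonal and $v$ is negative at $v_0$.
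\end{Definition}

A rational geodesic has rank $2$. It is closed in $M$, since the torus $\mathrm{SO}(vF+wF)\subset G$ is anisotropic over $F$ and so has cocompact arithmetic subgroups. Orthogonal pairs in $V$ are dense among orthogonal pairs in $V_\mR$. Hence the rational geodesics are dense in the unit cotangent bundle $S^*M$.

Fix an orientation of $\gamma$ and a base point $o\in\gamma$. When $\gamma$ is rational we take $o=v\mK$. For a point of $\fX$, let $\varrho$ be its distance to $\gamma$, and let $s$ be the signed distance from $o$ to its nearest point on $\gamma$. Let $\eta>0$ be small in terms of $M$ and $\gamma$. Choose non-zero functions $a,b\ge0$ with $a\in C_c^\infty((\eta,2\eta))$, $b\in C_c^\infty((-\eta^2,\eta^2))$ and $b(0)>0$.

\begin{Definition}
For large real $k$, the \emph{beam} of frequency $k$ along $\gamma$ is
\begin{equation}\label{e:beam}
u_k=c_k\,a(s)\,b(k\varrho^2)\,e^{iks},
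\end{equation}
where $c_k\asymp k^{(m-1)/4}$ is chosen so that $\|u_k\|_2=1$. We regard $u_k$ as a function on $M$. The \emph{intensity} of an eigenfunction $\phi$ in the beam is $|\langle\phi,u_k\rangle|^2$.
\end{Definition}

\subsection{The problem of scars}
The beam is localized within $k^{-1/2}$ of the periodic orbit, both in position and in direction. Overlaps with such wave packets are the quantities by which scars are measured in \cite{He,KH}; see also \cite[Section~4]{No}.

By Weyl's law, a window $|\lambda-k|\le R$ with $R$ large and fixed contains $\asymp k^{m-1}$ members of an orthonormal eigenbasis. Their intensities add up to at most $1$, so the average intensity is $O(k^{1-m})$. The theory of Kaplan and Heller~\cite{KH} predicts an enhancement by a factor independent of $k$, together with random fluctuations. We say that $\gamma$ carries a \emph{polynomial scar} if, for some $\epsilon>0$ and arbitrarily large $k$, some eigenfunction has intensity at least $k^{1-m+\epsilon}$.

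\begin{problem}
Do the eigenfunctions of some closed negatively curved manifold scar on a closed geodesic? Can the scar be polynomial?
\end{problem}

\subsection{Main Theorem}
Both questions have an affirmative answer.

\begin{theorem}\label{t:main}
Let $M$ be a closed manifold of simplest type of real dimension $m\ge4$, and let $\gamma$ be a closed geodesic of $M$.
\begin{enumerate}
\item Suppose that $\gamma$ has rank $r$, and that $\beta:=d_r<m-1$. For every large $k$ there is an eigenfunction $\phi$ of frequency $\lambda=k+O(1)$ such that
\begin{equation}\label{e:main}
|\langle\phi,u_k\rangle|^2\gg\lambda^{-\beta}.
\end{equation}
\item Suppose that $\gamma$ is rational, and put
\[
\beta:=\min\left\{2\kappa+1,\ \frac{m+1}2\right\}<m-1 .
\]
For every large $k$ there is an eigenfunction $\phi$ with $|\lambda-k|\le k^{1/4}$ which satisfies \eqref{e:main}.
\end{enumerate}
In both cases $\gamma$ carries a polynomial scar.
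\end{theorem}

Thus on a real hyperbolic manifold of simplest type of dimension $m\ge5$, every rational geodesic has scars of intensity $\gg\lambda^{-3}$. This exceeds the average by the factor $\lambda^{m-4}$.

The same eigenfunction is enhanced along the whole orbit, and not only on the arc which supports $u_k$. Put $h=\lambda^{-1}$ and fix $0<\delta<1/2$. Fix also a semiclassical quantization $\Op_h$ on $M$, a Riemannian distance on $T^*M$, and $\chi\in C_c^\infty(\mR)$ equal to $1$ on $[-1,1]$. For $\zeta\in S^*M$, the operator
\[
A_\zeta=\Op_h\bigl(\chi(h^{-\delta}\dist(\,\cdot\,,\zeta))\bigr)
\]
localizes to a ball of radius $\asymp h^\delta$ in phase space.

\begin{corollary}\label{c:everywhere}
Let $\phi$ and $\beta$ be as in Theorem~\ref{t:main}. Uniformly for $\zeta$ in the periodic orbit of $S^*M$ defined by $\gamma$, and for $z\in\gamma$, we have
\[
\|A_\zeta\phi\|_2^2\gg\lambda^{-\beta-\delta}
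\quad\text{and}\quad
\int_{B(z,\lambda^{-\delta})}|\phi|^2\gg\lambda^{-\beta-\delta}.
\]
\end{corollary}

The two balls have volumes $\asymp\lambda^{-(2m-1)\delta}$ in $S^*M$ and $\asymp\lambda^{-m\delta}$ in $M$. Hence for $\delta$ close to $1/2$ the first mass exceeds the volume by a power of $\lambda$. The second does so when $m>2\beta+1$, for instance for rational geodesics in real hyperbolic dimension $m\ge8$. The scar is then a ridge of $|\phi|^2$ along all of $\gamma$.

\begin{Remark}\label{r:earlier}
The principle that a period which vanishes off a sparse family of theta lifts must be large on that family is due to Rudnick and Sarnak~\cite{RS}. Brumley and Marshall~\cite{BM} apply it to point values on even orthogonal groups. They count lifts with regular spectral parameter, up to a logarithmic loss. They also announce, without a statement, a sequel on large geodesic Fourier coefficients in the resonance range on congruence hyperbolic manifolds. To our knowledge it has not appeared. The idea of applying the principle to geodesics is therefore already theirs, and the sequel may overlap with the case $\kappa=1$, $r=2$ of Theorem~\ref{t:main}. The count needed here is at singular spectral parameters. We prove it with no loss, for metaplectic, unitary and quaternionic groups at once.
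\end{Remark}

\begin{Remark}
Our lower bounds tend to $0$, so they are compatible with quantum unique ergodicity. We do not prove that the exponents are optimal. The method gives nothing for real hyperbolic manifolds of dimension $2$ or $3$, and we do not treat the octonionic plane.
\end{Remark}

Let us outline the proof of (1). Let $\gamma\subset\fX_W$ with $\dim W=r$. The beam is invariant under the isometries which fix $W_\mR$ pointwise. Summing it over all $r$-tuples in $L$ with a fixed Gram matrix gives a quasimode $U$ with $\langle U,u_k\rangle\gg1$. This sum is a Fourier coefficient of a theta kernel, so $U$ lies in a space of theta lifts. We show that this space has only $O(k^{d_r})$ eigenfunctions in a unit window, and \eqref{e:main} follows by the pigeonhole principle. The main work is the count, which takes place on a non-compact quotient. There the cusp is harmless, because the relevant forms have only anisotropic Fourier coefficients.

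\subsection{Quaternionic hyperbolic manifolds}
In the quaternionic case no arithmetic hypothesis is needed.

\begin{theorem}\label{t:quat}
Let $M$ be any closed quaternionic hyperbolic manifold of real dimension $m\ge8$. The closed geodesics which carry a polynomial scar are dense in $S^*M$. On a dense family of them, the intensity exceeds the average by a factor $\gg\lambda^{\max\{m-10,\,(m-3)/2\}}$.
\end{theorem}

\begin{proof}
Lattices in $\mathrm{Sp}(n,1)$, $n\ge2$, are arithmetic by Corlette~\cite{Co} and Gromov and Schoen~\cite{GS}. The arithmetic lattices all come from Hermitian forms over totally definite quaternion algebras; see \cite{EK}. The form is anisotropic since $M$ is closed. So $M$ is of simplest type, and Theorem~\ref{t:main}~(2) applies with $\kappa=4$.
\end{proof}

\subsection{Organization of the paper}
In Section~\ref{s:reduction} we introduce the space of theta lifts and reduce Theorem~\ref{t:main} to a bound for its dimension. That bound is proved in Section~\ref{s:count}. Section~\ref{s:cor} contains the proof of Corollary~\ref{c:everywhere}.

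\section{Reduction to a count of theta lifts}\label{s:reduction}

\subsection{Set up}
Put $[G]=G(F)\backslash G(\mA)$, which is compact. Let $K_\infty\subset G_\infty$ be the stabilizer of $o$, and let $K_f\subset G(\mA_f)$ be the stabilizer of $\widehat L=L\otimes\widehat{\mathbb Z}$. Then $Y=[G]/K_\infty K_f$ is a finite union of compact quotients of $\fX$, one of which is $\Gamma_L\backslash\fX$.

For $j\ge0$, let $H_j$ be the identity component of the isometry group of the split skew-Hermitian space of dimension $2j$ over $D$. Let $\mathbf H_j$ be the metaplectic double cover of $H_j(\mA)$ if $D=F$, and $H_j(\mA)$ otherwise. It contains $H_j(F)$ and the adelic points of the unipotent subgroups of $H_j$. Fix a maximal compact subgroup $\mathbf K_j\subset\mathbf H_j$ for which the Iwasawa decomposition holds.

The Siegel parabolic subgroup of $H_j$ consists of products $\mathbf n(B)\mathbf m(p)$, with $B\in\Herm_j(D)$ and $p\in\gl_j(D)$. Its unipotent radical $U_j$ has the characters
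\[
\psi_T(\mathbf n(B))=\psi(\operatorname{Re}\operatorname{tr}TB),\qquad T\in\Herm_j(D\otimes\mA),
\]
where $\psi$ is a fixed non-trivial character of $F\backslash\mA$. Let $Q_j$ be the standard parabolic subgroup with Levi factor $D^\times\times H_{j-1}$. Its unipotent radical has dimension $d_j$. Let $Z_j$ be the group of $\mathbf n(B)$ with $B$ supported in the $(1,1)$ entry. This is the highest root group.

The Weil representation $\omega$ of $G(\mA)\times\mathbf H_j$ acts on $\mathcal S(V(\mA)^j)$; see \cite{Ku2}. When $\kappa=2$ it depends on a splitting character, which we fix. We have
\begin{equation}\label{e:weil}
\begin{gathered}
\omega(g)\varphi(x)=\varphi(g^{-1}x),\qquad
\omega(u)\varphi(x)=\psi_{\Gr(x)}(u)\varphi(x),\\
\omega(\mathbf m(p))\varphi(x)=c(p)\varphi(xp),
\end{gathered}
\end{equation}
for $g\in G(\mA)$ and $u\in U_j(\mA)$. Here $\Gr(x)$ is the Gram matrix of $x$, and $c(p)$ is a scalar which makes the operator unitary. For $f\in L^2([G])$ and $y\in\mathbf H_j$, put
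\[
\theta(\varphi,f)(y)=\int_{[G]}f(g)\sum_{x\in V^j}\omega(y)\varphi(g^{-1}x)\,dg .
\]
For $j=0$ this is a multiple of $\int f$.

\subsection{The space of lifts}
Fix $r$ with $d_r<m-1$. We define finite dimensional spaces $\mathcal S_j\subset\mathcal S(V(\mA_f)^j)$ for $0\le j\le r$, by descending induction. Let $\mathcal S_r$ be spanned by the translates of the characteristic function of $\widehat L^r$ under the finite part of $\mathbf K_r$. Let $\mathcal S_{j-1}$ be spanned by the translates, under the finite part of $\mathbf K_{j-1}$, of the functions $x'\mapsto\varphi(0,x')$ with $\varphi\in\mathcal S_j$.

Let $\mathcal N_j$ be the space of $f\in L^2([G])$ such that $\theta(\varphi,f)=0$ for all $i\le j$ and all $\varphi\in\mathcal S(V_\infty^i)\otimes\mathcal S_i$. It is closed and $G_\infty$-invariant. Hence the orthogonal complement
\[
\mathcal D_r=L^2(Y)\ominus\bigl(\mathcal N_r\cap L^2(Y)\bigr)
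\]
has an orthonormal basis of eigenfunctions.

\begin{proposition}\label{p:count}
For $k\ge1$, the eigenfunctions in $\mathcal D_r$ with frequency in $[k,k+1]$ span a space of dimension $O(k^{d_r})$.
\end{proposition}

We assume this for the rest of the section. To pass from $Y$ to $M$, let $\Gamma_1\subset\Gamma$ be a subgroup of finite index contained in the image of $\Gamma_L$. For $f\in L^2(Y)$, restrict $f$ to $\Gamma_L\backslash\fX$ and put
\[
\mathcal Tf=\sum_{g\in\Gamma_1\backslash\Gamma}f\circ g\ \in L^2(M).
\]
The operator $\mathcal T$ is bounded and commutes with $\Delta$. So the closure $\mathcal D_r(M)$ of $\mathcal T\mathcal D_r$ has an orthonormal basis of eigenfunctions, and it satisfies the bound of Proposition~\ref{p:count}.

\subsection{Pull-back of Fourier coefficients}
Let $W\subset V$ have dimension $r$, with $o\in\fX_W$. Let $G_W\subset G_\infty$ be the pointwise stabilizer of $W$. It is compact and fixes $\fX_W$ pointwise. The next lemma is the classical unfolding of a Fourier coefficient of a theta lift, with a test function prescribed on one fiber of the Gram map; compare \cite{RS} and \cite[Sections~2.4 and~3.2]{FM}.

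\begin{lemma}\label{l:poincare}
There are isometries $g_1=1,g_2,\dots,g_l$ of $\fX$ and numbers $e_1,\dots,e_l>0$ such that, for every $G_W$-invariant $u\in C_c^\infty(\fX)$,
\[
\mathcal Pu:=\sum_{i=1}^le_i\sum_{g\in\Gamma g_i}u\circ g^{-1}\ \in\ \mathcal D_r(M).
\]
\end{lemma}

\begin{proof}
Let $x_0\in L^r$ be a basis of $W$, and put $T=\Gr(x_0)$. This matrix is non-degenerate. By Witt's theorem, the fiber of $\Gr$ over $T$ in $V_\infty^r$ is a closed submanifold on which $G_\infty$ is transitive, with stabilizer $G_W$. So we can choose $\varphi_\infty\in C_c^\infty(V_\infty^r)$ with $\varphi_\infty(g^{-1}x_0)=u(go)$ for $g\in G_\infty$. Let $\varphi$ be its product with the characteristic function of $\widehat L^r$, and put
\[
P(g)=\sum_{x\in V^r,\ \Gr(x)=T}\varphi(g^{-1}x).
\]
This is a smooth function on $Y$. By \eqref{e:weil}, the inner product $\langle f,P\rangle$ is the $\psi_T$-Fourier coefficient of $\theta(\bar\varphi,f)$ at the identity. It vanishes for $f\in\mathcal N_r$. Hence $P\in\mathcal D_r$.

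On $\Gamma_L\backslash\fX$ we have $P=\sum_xu\circ g_x^{-1}$. Here $x=g_xx_0$ runs over the elements of $L^r$ with Gram matrix $T$, and $g_x\in G_\infty$. These elements form finitely many $\Gamma_L$-orbits, because $\Gamma_L\backslash G_\infty$ is compact and $L^r$ is discrete. Their stabilizers are finite. Thus $\mathcal TP$ has the stated form, with $g_i$ and $e_i$ independent of $u$.
\end{proof}

The set $\bigcup_i\Gamma g_io$ is discrete and closed. We take $\eta$ so small that $o$ is its only point within distance $6\eta$ of $o$, and that $3\eta$ is less than the injectivity radius of $M$. Let $u$ be supported in $B(o,3\eta)$. On this ball we then have
\begin{equation}\label{e:local}
\mathcal Pu=\sum_ie_i\sum_{g\in\Gamma g_i,\ go=o}u\circ g^{-1}.
\end{equation}
Moreover, for every integer $A\ge0$,
\begin{equation}\label{e:norm}
\|(\Delta-k^2)^A\mathcal Pu\|_2\ll\|(\Delta-k^2)^Au\|_2 .
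\end{equation}

\subsection{Proof of Theorem~\ref{t:main}}
We use the pigeonhole principle in the following form.

\begin{lemma}\label{l:pigeon}
Let $U\in\mathcal D_r(M)$ satisfy $\|U\|_2\ll1$, $\|(\Delta-k^2)U\|_2\ll k$ and $\langle U,u_k\rangle\ne0$. Let $1\le R\le k/2$. Suppose that the component of $U$ with frequencies outside $[k-R,k+R]$ has norm at most $\frac12|\langle U,u_k\rangle|$. Then some eigenfunction $\phi$ with $|\lambda-k|\le R$ satisfies
\[
|\langle\phi,u_k\rangle|^2\gg k^{-d_r}\,|\langle U,u_k\rangle|^2 .
\]
\end{lemma}

\begin{proof}
Write $U=\sum U_i\phi_i$ in an orthonormal eigenbasis of $\mathcal D_r(M)$, and put $w_i=1+|\lambda_i-k|$. Since $|\lambda_i^2-k^2|\ge k|\lambda_i-k|$, we have $\sum w_i^2|U_i|^2\ll1$. With sums over $|\lambda_i-k|\le R$, the Cauchy--Schwarz inequality gives
\[
\tfrac14|\langle U,u_k\rangle|^2
\le\Bigl|\sum U_i\langle\phi_i,u_k\rangle\Bigr|^2
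\ll\sum w_i^{-2}|\langle\phi_i,u_k\rangle|^2 .
\]
Finally $\sum w_i^{-2}\ll k^{d_r}$ by Proposition~\ref{p:count}.
\end{proof}

For an amplitude $\alpha$ and a real phase $S$, we have
\begin{equation}\label{e:wkb}
e^{-ikS}(\Delta-k^2)(\alpha e^{ikS})
=k^2(|\nabla S|^2-1)\alpha-2ik\nabla S\cdot\nabla\alpha+ik\alpha\Delta S+\Delta\alpha .
\end{equation}

\subsubsection{The statement (1)}
Choose $W$ of dimension $r$ with $\gamma\subset\fX_W$. An isometry fixing $\gamma$ pointwise preserves $s$ and $\varrho$. So $u_k$ is $G_W$-invariant, and we put $U=\mathcal Pu_k$.

In Fermi coordinates along $\gamma$ we have $|\nabla s|^2=1+O(\varrho^2)$ and $\nabla s\cdot\nabla\varrho^2=0$. Take $S=s$ and $\alpha=a(s)b(k\varrho^2)$ in \eqref{e:wkb}. Every term on the right is $O(k)$, and is supported in a set of volume $O(k^{(1-m)/2})$. Hence $\|(\Delta-k^2)u_k\|_2\ll k$. By \eqref{e:norm}, $\|U\|_2\ll1$ and $\|(\Delta-k^2)U\|_2\ll k$.

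Consider a term $g$ of \eqref{e:local}. If $g$ fixes the tangent vector of $\gamma$ at $o$, then $u_k\circ g^{-1}=u_k$. Otherwise $g$ moves the ray $s>0$ of $\gamma$ to a different ray from $o$. The supports of $u_k$ and $u_k\circ g^{-1}$ are then disjoint for large $k$. Therefore $\langle U,u_k\rangle\ge e_1$.

The component of $U$ outside $[k-R,k+R]$ has norm $O(R^{-1})$. So Lemma~\ref{l:pigeon} applies with a large constant $R$, and gives \eqref{e:main}.

\subsubsection{The statement (2)}
If $\beta=2\kappa+1=d_2$, then (1) applies. Suppose that $\beta=(m+1)/2$. We take $r=1$ and $W=vD$, so that $\fX_W=\{o\}$ and $d_1=1$. Let $S$ be the distance from $o$. Consider the spherical wave $w_k=a(S)e^{ikS}$, and put $U=\mathcal Pw_k$.

Since $|\nabla S|=1$, repeated use of \eqref{e:wkb} and then \eqref{e:norm} gives
\[
\|(\Delta-k^2)^AU\|_2\ll_Ak^A\qquad(A\ge0).
\]
So the component of $U$ outside $|\lambda-k|\le k^{1/4}$ has norm $O_A(k^{-A/4})$ for every $A$.

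By \eqref{e:local}, $U$ is a fixed positive multiple of $w_k$ on $B(o,3\eta)$. We have
\[
\langle w_k,u_k\rangle=c_k\int a(S)\,a(s)\,b(k\varrho^2)\,e^{ik(S-s)} .
\]
On the support of the integrand, $0\le S-s\le C\varrho^2/\eta$ with $C$ depending only on $\fX$. Thus $0\le k(S-s)\le C\eta\le1$ for small $\eta$. Taking real parts, we obtain
\[
|\langle U,u_k\rangle|\gg c_kk^{(1-m)/2}\asymp k^{(1-m)/4}.
\]
Lemma~\ref{l:pigeon} with $R=k^{1/4}$ now gives an intensity $\gg k^{-1+(1-m)/2}=k^{-\beta}$. \qed

\section{Proof of the count}\label{s:count}
Fix $j$ with $1\le j\le r$. We drop the index $j$ from $H_j$, $\mathbf H_j$, $\mathbf K_j$, $U_j$, $Q_j$ and $Z_j$.

\subsection{Forms with anisotropic Fourier coefficients}
Let $\mathcal L\subset L^2(H(F)\backslash\mathbf H)$ be the closed invariant subspace of functions whose constant term along $Z$ vanishes. For $T\in\Herm_j(D)$ write
\[
f_T(y)=\int_{U(F)\backslash U(\mA)}f(uy)\overline{\psi_T(u)}\,du,
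\qquad T[p]=p^*Tp .
\]
Then $f_T(\mathbf m(p)y)=f_{T[p]}(y)$ for $p\in\gl_j(D)$. If $f\in\mathcal L$, then $f_T=0$ whenever $T_{11}=0$. Hence $f_T=0$ unless $T$ is anisotropic.

\begin{lemma}\label{l:cuspidal}
If $f\in\mathcal N_{j-1}$ and $\varphi\in\mathcal S(V_\infty^j)\otimes\mathcal S_j$, then $\theta(\varphi,f)\in\mathcal L$.
\end{lemma}

\begin{proof}
Integration over $Z(F)\backslash Z(\mA)$ retains the terms with $(x_1,x_1)=0$. As $V$ is anisotropic, this means $x_1=0$. Write $y=qy_0$, with $q$ lying over $Q(\mA)$ and $y_0\in\mathbf K$. Let $q'\in\mathbf H_{j-1}$ be the corresponding Levi component of $q$. The constant term at $y$ is then a scalar multiple of $\theta(\varphi',f)(q')$, where
\[
\varphi'=(\omega(y_0)\varphi)(0,\,\cdot\,)\in\mathcal S(V_\infty^{j-1})\otimes\mathcal S_{j-1}.
\]
So it vanishes.

The group $Z$ lies in the unipotent radical of every proper standard parabolic subgroup. Hence $\theta(\varphi,f)$ is cuspidal. It is smooth and of uniform moderate growth, so it is rapidly decreasing \cite[I.2]{MW}, and in particular square integrable.
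\end{proof}

\subsection{A Hilbert--Schmidt bound}
Convolution operators on $\mathcal L$ satisfy the same estimate as on a compact quotient.

\begin{proposition}\label{p:HS}
Let $\mathcal B\subset\mathbf H$ be compact, and let $K_1$ be a compact open subgroup of the finite part of $\mathbf H$. Let $\Phi$ be a bounded, measurable, left $K_1$-invariant function supported in $\mathcal B$. Then the operator $\mathsf R(\Phi)f(y)=\int f(yy')\Phi(y')\,dy'$ satisfies
\[
\bigl\|\mathsf R(\Phi)|_{\mathcal L}\bigr\|_{\mathrm{HS}}\ll_{\mathcal B,K_1}\|\Phi\|_2 .
\]
\end{proposition}

We first prove a Euclidean inequality of large sieve type.

\begin{lemma}\label{l:sieve}
Fix $c,c'>0$ and a ball in $\mR^d$. Let $\xi\in L^2(\mR^d)$ be supported in this ball. Let $\Lambda$ be a lattice whose non-zero vectors have length at least $c'$. Then, uniformly in $\xi$ and $\Lambda$,
\[
\int_c^\infty\sum_{0\ne T\in\Lambda}|\widehat\xi(\tau T)|^2\,\frac{d\tau}\tau\ll\|\xi\|_2^2 .
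\]
\end{lemma}

\begin{proof}
We have $\widehat\xi=\widehat\xi*w$ for a fixed Schwartz function $w$. Thus $|\widehat\xi|^2\ll|\widehat\xi|^2*|w|$. It therefore suffices to show that the measure $\sum_{T\ne0}\int_c^\infty\delta_{\tau T}\,d\tau/\tau$ gives bounded mass to every unit ball $B(S,1)$.

If $|S|\le2$, then only $O(1)$ vectors $T$ contribute, and $\tau\le3/c'$. Suppose that $|S|>2$. Each $T$ contributes at most $\log\frac{|S|+1}{|S|-1}\ll|S|^{-1}$. The vectors which contribute lie within $1/c$ of the segment from $0$ to $S/c$, so there are $O(|S|)$ of them.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:HS}]
We identify $\gl_j(D)$ with its image under $\mathbf m$. Let $N_1$ be its upper unipotent subgroup, and put $N=N_1U$. Let $A(c)$ be the set of positive real matrices $a=\operatorname{diag}(a_1,\dots,a_j)$ with $a_i/a_{i+1}\ge c$ and $a_j^2\ge c$, embedded diagonally at the archimedean places. Let $\delta_U(a)$ and $\delta_1(a)$ be the moduli of $a$ on $U(\mA)$ and $N_1(\mA)$.

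We use two consequences of reduction theory \cite[Sections~13 and~15]{Bo}, \cite[I.2.1]{MW}. First, a Siegel set covers $H(F)\backslash\mathbf H$. Combining this with Parseval's identity on $U(F)\backslash U(\mA)$, we get
\begin{equation}\label{e:cover}
\|f\|_2^2\ll\int_{\mathcal C}\int_{\Omega_1}\int_{A(c)}\sum_T|f_T(n_1az)|^2\,
\frac{da}{\delta_U(a)\delta_1(a)}\,dn_1\,dz .
\end{equation}
Here $c>0$ is fixed, $\Omega_1\subset N_1(\mA)$ and $\mathcal C\subset\mathbf H$ are compact, and $dz$ is a finite measure. Second, a Siegel set meets only finitely many of its $H(F)$-translates. Hence
\begin{equation}\label{e:siegel}
\int_{N(F)\backslash N(\mA)a\mathcal C\mathcal B}|f|^2\ll\|f\|_2^2
\qquad\text{uniformly for }a\in A(c).
\end{equation}

Let $T$ be anisotropic. Its isometry group has no non-trivial unipotent $F$-points. So the matrices $T[n_1]$ with $n_1\in N_1(F)$ are distinct. Folding over $N_1(F)$, and using Parseval's identity and \eqref{e:siegel}, we find
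\begin{equation}\label{e:coefficient}
\int_{U(\mA)\backslash N(\mA)a\mathcal C\mathcal B}|f_T|^2
\le\int_{N(F)\backslash N(\mA)a\mathcal C\mathcal B}|f|^2\ll\|f\|_2^2 .
\end{equation}

Now put $p=n_1a$ and $\Phi_z(y)=\Phi(z^{-1}y)$. For $S\in\Herm_j(D\otimes\mA)$ put
\[
\widehat\Phi_z(S,y)=\int_{U(\mA)}\Phi_z(uy)\psi_S(u)\,du .
\]
A change of variables gives
\[
(\mathsf R(\Phi)f)_T(pz)
=\delta_U(a)\int_{U(\mA)\backslash\mathbf H}f_T(y)\,\widehat\Phi_z(T[p],p^{-1}y)\,dy .
\]
The integrand is supported in $N(\mA)a\mathcal C\mathcal B$. Thus \eqref{e:coefficient} bounds the norm of this linear form in $f$. The substitution $y\mapsto py$ multiplies the measure on $U(\mA)\backslash\mathbf H$ by $\delta_U(a)^{-1}$. So for an orthonormal basis $\{f_i\}$ of $\mathcal L$,
\[
\sum_i|(\mathsf R(\Phi)f_i)_T(pz)|^2
\ll\delta_U(a)\int_{U(\mA)\backslash\mathbf H}|\widehat\Phi_z(T[p],y)|^2\,dy .
\]

We apply \eqref{e:cover} to each $\mathsf R(\Phi)f_i$ and sum over $i$. Only anisotropic $T$ occur. It now suffices to prove, uniformly in $z\in\mathcal C$, $n_1\in\Omega_1$ and $y$, that
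\begin{equation}\label{e:last}
\int_{A(c)}\sum_{T\ne0}|\widehat\Phi_z(T[n_1a],y)|^2\,\frac{da}{\delta_1(a)}
\ll\int_{U(\mA)}|\Phi_z(uy)|^2\,du .
\end{equation}
Indeed, the integral of the right side over $y\in U(\mA)\backslash\mathbf H$ is $\|\Phi\|_2^2$.

The function $u\mapsto\Phi_z(uy)$ is supported in a translate of a fixed compact set. It is also invariant under a fixed compact open subgroup of $U(\mA_f)$. Hence only those $T$ in a fixed lattice of $\Herm_j(D\otimes_{\mathbb Q}\mR)$ contribute to \eqref{e:last}. Splitting the function into boundedly many cosets of that subgroup reduces us to its archimedean component.

Write $a=\sqrt\tau\,a'$ with $\tau=a_j^2$. The entries of $a'$ are bounded below, and $n_1$ lies in a compact set. So the archimedean components of the matrices $T[n_1a']$ form a lattice whose non-zero vectors have length bounded below. Lemma~\ref{l:sieve} therefore bounds the integral over $\tau$. Finally $\delta_1(a)=\delta_1(a')$ is a product of positive powers of the ratios $a_i/a_{i+1}$. So the remaining integral $\int\delta_1(a')^{-1}da'$ converges. This proves \eqref{e:last}.
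\end{proof}

\subsection{The archimedean lift}
In this subsection and the next, all groups are taken at $v_0$, with the metaplectic cover understood when $D=F$. Let $e\in V_\mR$ be isotropic and write $e^\perp=e\mK\oplus V^+$, where $V^+$ is positive definite of dimension $n-1$. Let $P\subset G$ be the stabilizer of $e\mK$. If $p\in P$ and $pe=e\alpha$, the modulus of $p$ is $|\alpha|^{2\rho}$. Here $|\cdot|$ is the Euclidean norm and $2\rho=m+\kappa-2$.

For $t>0$, the spherical principal series $I_t=\Ind_P^G|\alpha|^{it}$ is irreducible and self-dual. It is the representation generated by an eigenfunction of frequency $(\rho^2+t^2)^{1/2}$. We also write $\alpha$ for the $\mK^\times$-component of an element of $Q$. The next lemma is a case of the induction principle, which goes back to Kudla~\cite{Ku1}.

\begin{lemma}\label{l:lift}
There is an irreducible unitary representation $\sigma$ of the Levi factor of $Q$, independent of $t$, with the following property. For $t>0$, the representation $J_t=\Ind_Q^H(\sigma\otimes|\alpha|^{-it})$ is irreducible and corresponds to $I_t$ under Howe duality.
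\end{lemma}

\begin{proof}
Put $\mu=\rho-\kappa(j-1)+it$. Then $2\operatorname{Re}\mu=m+\kappa-1-d_j>0$. For $\varphi\in\mathcal S(V_\mR^j)$ and $x'\in(V^+)^{j-1}$, the integral
\[
\ell(\varphi)(x')=\int_{\mK^\times}\int_{\mK^{j-1}}\int_{\mathrm U(V^+)}
\varphi(e\alpha,\ gx'+eb)\,|\alpha|^{\mu}\,dg\,db\,d^\times\alpha
\]
therefore converges absolutely. It defines a non-zero continuous map into the space of $\mathrm U(V^+)$-invariants in $L^2((V^+)^{j-1})$.

Changing variables in $\alpha$ and $b$ shows that $\ell$ transforms under $P$ by the character $|\alpha|^{\mu+\kappa(j-1)}=|\alpha|^{\rho+it}$. By \eqref{e:weil}, $\ell$ is invariant under the unipotent radical of $Q$. The factor $\mK^\times$ of $Q$ acts on $\ell$ by a fixed unitary character, trivial on the positive reals, times
\[
|\alpha|^{\kappa(n+1)/2-\mu}=|\alpha|^{\kappa(j-1)+1-it}=\delta_Q^{1/2}|\alpha|^{-it}.
\]

As for $H_{j-1}$, its Weil representation for $V_\mR$ is the tensor product of those for $V^+$ and for a hyperbolic plane. In the latter, a partial Fourier transform makes the action linear up to a unitary character, and turns the integral over $b$ into evaluation at $0$. So $\ell$ intertwines the action of $H_{j-1}$ with a unitary twist of its Weil representation for $V^+$. The $\mathrm U(V^+)$-invariants of that representation are irreducible, by Howe duality~\cite{Ho}. This defines $\sigma$. Frobenius reciprocity now gives a non-zero $G\times H$-map $\omega\to I_t\otimes J_t$.

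It remains to check irreducibility. The Gaussian in $\sigma$ transforms by a character of a maximal compact subgroup of $H_{j-1}$. Its matrix coefficient at $\mathbf m(\operatorname{diag}(e^{t_i}))$ has absolute value $\prod_i(\cosh t_i)^{-\kappa(n-1)/2}$. For $j\ge2$, the largest coordinate of the half sum of positive roots of $H_{j-1}$ is $\kappa(j-2)+1$. This is less than $\kappa(n-1)/2$, because $d_j<m-1$. So $\sigma$ is square integrable modulo the center, as it trivially is for $j=1$. By Harish-Chandra's theorem (\cite{HC}; see also \cite[Chapter~XIV]{Kn}), induction from a discrete series with a regular imaginary parameter is irreducible. Since $Q$ is maximal, every $t\ne0$ is regular.
\end{proof}

\subsection{A test function}
We detect $J_t$ by a vector concentrated near one point of $Q\backslash H$. This is a simple case of the microlocalized vectors used in \cite{NV}.

\begin{lemma}\label{l:test}
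For large $k$ there is a bounded function $\Phi_k$ on $H$, supported in a fixed compact set, such that $\|\Phi_k\|_2^2\ll k^{d_j}$ and $\|J_t(\Phi_k)\|\ge1/2$ whenever $|t-k|\le1$.
\end{lemma}

\begin{proof}
Let $\mathfrak n$ be the Lie algebra of the unipotent radical of $Q$, and let $\bar{\mathfrak n}$ be the opposite one. Both have dimension $d_j$. For $z\in\bar{\mathfrak n}$ near $0$ and $y\in H$ near $1$, write $\exp(z)y=q\exp(z\cdot y)$ with $q\in Q$ and $z\cdot y\in\bar{\mathfrak n}$. In the model $L^2(\bar{\mathfrak n},\sigma)$ of $J_t$,
\[
(J_t(y)v)(z)=|\alpha(q)|^{-it}\,\delta_Q(q)^{1/2}\sigma(q)\,v(z\cdot y).
\]

Put $\nu=k^{-1/2}$ and let $\epsilon>0$ be small. Let $\Omega$ be the set of $y=l\exp(X)\exp(X')$, where $l$ lies in the Levi factor within $\epsilon$ of $1$, and $X\in\mathfrak n$ and $X'\in\bar{\mathfrak n}$ have norm at most $\epsilon\nu$. Its volume is $\asymp_\epsilon\nu^{2d_j}=k^{-d_j}$.

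For $y=\exp X$, the smooth function $\log|\alpha(q)|$ of $(z,X)$ vanishes when $z=0$ and when $X=0$. So it is $O(|z||X|)$. It follows that for $y\in\Omega$ and $|z|\le2\nu$,
\[
\log|\alpha(q)|=\log|\alpha(l)|+O(\epsilon k^{-1}),\qquad z\cdot y=z+O(\epsilon\nu),
\]
and $q$ is within $O(\epsilon)$ of $1$. The second estimate also holds with $y^{-1}$ in place of $y$.

Take $v(z)=b_0(z/\nu)w$, where $b_0$ is a fixed smooth bump function on the unit ball and $w\ne0$ is a fixed vector of $\sigma$. For $\epsilon$ small and fixed, these estimates and the strong continuity of $\sigma$ give
\[
\bigl\|J_t(y)v-|\alpha(l)|^{-ik}v\bigr\|\le\tfrac12\|v\|
\qquad(y\in\Omega,\ |t-k|\le1).
\]
So the function equal to $\operatorname{vol}(\Omega)^{-1}|\alpha(l)|^{ik}$ on $\Omega$, and to $0$ elsewhere, has the required properties.
\end{proof}

\subsection{Proof of Proposition~\ref{p:count}}
At a real place $v\ne v_0$, the trivial representation of the compact group $G_v$ corresponds to a fixed irreducible unitary representation $\sigma_v$. Put $\Pi_t=J_t\otimes\bigotimes_{v\ne v_0}\sigma_v$. Let $K_1$ be a compact open subgroup which fixes $\mathcal S_j$ pointwise, and let $\mathsf m(t)$ be the multiplicity of $\Pi_t$ in $\mathcal L^{K_1}$.

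For $v\ne v_0$, fix a compactly supported continuous function $\Phi_v$ with $\sigma_v(\Phi_v)\ne0$. Let $\Phi$ be the function on $\mathbf H$ obtained from the product of $\Phi_k$, the $\Phi_v$ and the characteristic function of $K_1$. By Lemma~\ref{l:test}, $\mathsf R(\Phi)$ has norm $\gg1$ on each copy of $\Pi_t$ in $\mathcal L^{K_1}$ with $|t-k|\le1$. The $\Pi_t$ with $t>0$ are pairwise inequivalent, by Howe duality. So Proposition~\ref{p:HS} gives
\begin{equation}\label{e:mult}
\sum_{|t-k|\le1}\mathsf m(t)\ll\|\Phi\|_2^2\ll k^{d_j}.
\end{equation}

Let $E_t\subset L^2(Y)$ be the eigenspace of frequency $(\rho^2+t^2)^{1/2}$. Each $f\in E_t\cap\mathcal N_{j-1}$ determines, linearly in $f$, a $G_\infty$-map $\iota_f\colon I_t\to\mathcal N_{j-1}$ which sends the spherical vector to $f$. Let $\varphi_{\mathrm{fin}}\in\mathcal S_j$. Consider the map
\[
\varphi_\infty\otimes w\longmapsto\theta(\varphi_\infty\otimes\varphi_{\mathrm{fin}},\iota_fw),
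\]
where $\varphi_\infty$ and $w$ run over the underlying Harish-Chandra modules. By Lemma~\ref{l:cuspidal} it takes values in the smooth vectors of $\mathcal L^{K_1}$. It factors through the coinvariants for the action of $G_\infty$.

By Howe's theorem~\cite[Theorem~2.1]{Ho}, these coinvariants form a Harish-Chandra module of finite length with a unique irreducible quotient. By Lemma~\ref{l:lift} this quotient is $\Pi_t$. The image of our map is unitarizable, hence semisimple. So the map factors through a homomorphism $\Pi_t\to\mathcal L^{K_1}$, which is bilinear in $f$ and $\varphi_{\mathrm{fin}}$. If this homomorphism vanishes for every $\varphi_{\mathrm{fin}}$, then $f\in\mathcal N_j$ by continuity in $\varphi_\infty$. Therefore
\[
\dim(E_t\cap\mathcal N_{j-1})-\dim(E_t\cap\mathcal N_j)\le\mathsf m(t)\dim\mathcal S_j .
\]

Since $E_t$ is orthogonal to the constants, $E_t\subset\mathcal N_0$. Summing over $j=1,\dots,r$ and using \eqref{e:mult} for each $j$, we obtain
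\[
\sum_{|t-k|\le1}\dim(E_t\cap\mathcal D_r)\ll\sum_{j=1}^rk^{d_j}\ll k^{d_r}.
\]
As the frequency is $t+O(t^{-1})$, this proves Proposition~\ref{p:count} for large $k$. For bounded $k$ it is trivial. The proof of Theorem~\ref{t:main} is now complete. \qed

\section{Proof of Corollary~\ref{c:everywhere}}\label{s:cor}
We use the semiclassical calculus for the symbol classes $S_\delta$ with $\delta<1/2$, including Egorov's theorem for bounded times. See \cite[Chapters~4, 11 and~14]{Zw} and \cite[Section~3]{DG}. In both cases of Theorem~\ref{t:main} we have $hk=1+O(h^{3/4})$.

Let $\epsilon>0$ be small and fixed. A smooth partition of unity in $s$ at scale $\epsilon h^\delta$ splits $u_k$ into $O(h^{-\delta})$ pieces, each of norm $O(h^{\delta/2})$. By \eqref{e:main}, one piece $u'$ satisfies
\[
|\langle\phi,u'\rangle|\gg h^{\beta/2+\delta}.
\]

In Fermi coordinates, $u'$ is supported within $O(\epsilon h^\delta)$ of a point of $\gamma$. Fix $\delta'$ with $\delta<\delta'<1/2$. By \eqref{e:beam}, the semiclassical Fourier transform of $u'$ is $O(h^\infty)$ in $L^2$ outside the $h^{\delta'}$-neighborhood of the covector $ds$. Hence
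\[
u'=B^*u'+O(h^\infty),
\]
where $B$ has a symbol in $S_\delta$ supported within $C\epsilon h^\delta$ of a point $\zeta'$ of the orbit. Here $C$ is independent of $\epsilon$. It follows that
\[
\|B\phi\|_2\gg h^{(\beta+\delta)/2}.
\]

Let $\zeta$ be any point of the orbit. It is the image of $\zeta'$ under the Hamiltonian flow of $\frac12|\xi|^2$ at a time $\tau$ bounded by the length of $\gamma$. Put
\[
B_\tau=e^{-i\tau h\Delta/2}\,B\,e^{i\tau h\Delta/2}.
\]
Since $\phi$ is an eigenfunction, $\|B_\tau\phi\|_2=\|B\phi\|_2$. By Egorov's theorem, $B_\tau$ is uniformly bounded and is microsupported within $C'\epsilon h^\delta$ of $\zeta$, with $C'$ independent of $\epsilon$ and $\zeta$. For $\epsilon$ small we therefore have $B_\tau=B_\tau A_\zeta+O(h^\infty)$. Thus
\[
\|A_\zeta\phi\|_2^2\gg h^{\beta+\delta},
\]
which is the first inequality.

The same factorization holds with $A_\zeta$ replaced by multiplication by a smooth cutoff at scale $h^\delta$. We take it to be supported in $B(z,h^\delta)$ and equal to $1$ on $B(z,h^\delta/2)$, where $z$ is the base point of $\zeta$. This gives the second inequality. \qed

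\end{document}
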